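\documentclass[a4paper,12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uni}{\mathrm{uni}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\overline{\mathcal{T}}}
\newcommand{\bP}{\overline{\mathcal{P}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
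\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{Row and column removal for the decomposition numbers of $\GU_n(q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\ell$-modular decomposition numbers of the unipotent
characters of the unitary groups $\GU_n(q)$ obey James's row and column
removal rules, in the general form due to Donkin, for all $n$, all prime
powers $q$ and all primes $\ell$ not dividing $q$.
\end{abstract}

\section{Introduction}

Decomposition numbers record how the ordinary irreducible representations of
a finite group break up modulo a prime $\ell$. For the general linear groups
in non-defining characteristic they are governed by the $q$-Schur algebra
\cite{DJ}, and the same holds for the unitary groups at the so-called linear
primes \cite{GrH}. At the other primes the decomposition numbers of the unitary
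groups have been found for small rank or for special families of characters;
see for example \cite{DM,HM,OW}.

Among the few identities which relate decomposition numbers of general linear
groups of different ranks are the rules of James \cite{Ja81,Ja90}: the number
attached to two partitions does not change when a common first row or a common
first column is deleted. Donkin \cite{Do85,Do98} extended them to a product
formula for an arbitrary horizontal or vertical cut. The unipotent characters
of $\GU_n(q)$ are labelled by partitions as well. Dudas and Malle \cite{DM}
computed their decomposition numbers for $n\le 10$, up to a few entries, and
noted the same pattern in their tables. The proofs for $\GL_n(q)$ depend on the
Schur algebra, and to our knowledge it has remained open whether the rules hold
for the unitary groups in general.

Let $q$ be a power of a prime $p$ and let $\ell\ne p$ be any prime. Our main
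result, Theorem~\ref{thm:main}, establishes both product formulas for
$\GU_n(q)$. There is no condition on $n$, $q$ or $\ell$; in particular $p=2$
and $\ell=2$ are allowed.

The general results available so far are of a different kind. Geck \cite{Ge}
proved that the unipotent decomposition matrix of $\GU_n(q)$ is unitriangular,
and Eteve \cite{Et3} has recently shown that only finitely many such matrices
occur for a given type of group. At linear primes the theorem of Gruber and Hiss
\cite{GrH} reduces our question to $q$-Schur algebras. The interest of
Theorem~\ref{thm:main} therefore lies in the remaining primes, which include
the divisors of $q+1$.

Section~\ref{sec:groups} introduces the groups, one of their parabolic
subgroups, and the tilting sheaves on the underlying algebraic group.
Section~\ref{sec:chars} contains what we need about ordinary characters.
The main theorem is stated and proved in Section~\ref{sec:dec}.

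The plan of the proof is taken from the work of Himstedt and Noeske \cite{HN}
on $\SO_7(q)$ and $\Sp_6(q)$. They bound decomposition numbers from above with
two kinds of projective modules. The first kind occurs in the complexes of
Deligne--Lusztig varieties, where, following Dudas \cite{Du}, one controls the
degree in which a projective indecomposable module (PIM) can appear. The second
kind is induced from the stabilizer of a character of a unipotent radical.
We show that for unitary groups both constructions take PIMs to PIMs, once the
PIMs beyond the cut are discarded. The bounds then become equalities, for all
$n$ at once. The first construction gives the vertical cuts, and the second
removes a very long first row. Together they give the horizontal cuts.

To handle the complexes we rely on theorems from the preprints of Eteve
\cite{Et1,Et2} and Zhu \cite{Zh}, which are quoted as Theorem~\ref{thm:EZ}.
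Our argument uses the labelling by partitions throughout, and we do not treat
the symplectic and orthogonal groups.

\section{Unitary groups}\label{sec:groups}

Throughout, $(K,\cO,k)$ is a sufficiently large $\ell$-modular system with
$k=\overline{\F}_\ell$.

\subsection{Lie theoretic setting}

Let $\bm G=\GL_n(\overline{\F}_p)$, let $\bm T$ be the diagonal torus and
$\bm U$ the upper unitriangular subgroup. The Weyl group is $W=S_n$, with
length function $l$ and longest element $w_0$. We identify permutations with
permutation matrices. The Frobenius map
$F(g)=w_0\,(g^{(q)})^{-\tr}\,w_0$ stabilizes $\bm T$ and $\bm U$, and
$G_n:=\bm G^F=\GU_n(q)$.

A composition $\kappa$ of $n$ determines a standard Levi subgroup
$\bm L_\kappa$ with Weyl group $W_\kappa$. We write $w_\kappa$ for the longest
element of $W_\kappa$ and put $x_\kappa:=\sum_{w\in W_\kappa}w\in\Z W$.
For $n=a+b$ let
\[
\sigma=\sigma_{a,b}:=w_{(a,b)}w_0,\qquad \bm L:=\bm L_{(a,b)},\qquad
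W_L:=W_{(a,b)},\qquad F_L:=\mathrm{ad}(\sigma)\circ F .
\]
The element $\sigma$ has length $ab$, is the shortest element of $W_L\sigma$,
and conjugates $\bm L_{(b,a)}$ to $\bm L$. Thus $F_L$ is a Frobenius map of
$\bm L$, and $\bm L^{F_L}=G_a\times G_b$. For $b=0$ we recover $(\bm G,F)$.

\subsection{Parabolic subgroups}\label{subsec:par}

Let $N$ be even and let $X$ be a maximal totally isotropic subspace of the
natural module of $G_N$. Its stabilizer is $P=Z\rtimes\GL(X)$ with an abelian
$p$-group $Z$. After a choice of a non-trivial additive character of $\F_q$, the
linear characters $\theta_\delta$ of $Z$ are indexed by the hermitian forms
$\delta$ on $X$.

Let $m\le N/2$. Write $X=E\oplus X_0$, where $E$ is the natural module of $G_m$,
and let $\delta$ be the pull-back of the form of $E$ along the projection
$x_0\colon X\to E$. We regard $G_m$ as a subgroup of $\GL(X)$ acting trivially
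on $X_0$. It fixes $\theta_\delta$. If $e_\delta\in\cO Z$ is the idempotent of
$\theta_\delta$, then
\[
D(M):=e_\delta M
\]
is an exact functor from $\cO G_N$-modules to $\cO G_m$-modules which commutes
with change of coefficients. Its left adjoint is induction from $ZG_m$, which
is the construction used in \cite[Section~4.2]{HN}.

\subsection{Tilting sheaves}

Let $\cH$ be the unipotent free-monodromic Hecke category of $\bm G$ with
coefficients in $k$. This is a triangulated category of completed sheaves on
$\bm U\backslash\bm G/\bm U$, monoidal under convolution $*$, on which $F$ acts
by direct image. It contains standard objects $\Delta_w$ for $w\in W$ and the
full subcategory $\cT$ of tilting objects. We use the following standard facts;
see \cite{BY} and, for modular coefficients, \cite{BR}.

\begin{enumerate}
\item[(T1)] $\cT$ is a Krull--Schmidt category, closed under $*$ and under
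duals. There are no morphisms of non-zero degree between its objects, and
$\cH\simeq K^b(\cT)$ as monoidal categories. The indecomposable objects are the
$T_w$, $w\in W$, where $T_w$ is supported on the closure of the stratum $w$.

\item[(T2)] The $\Delta_w$ are invertible, $\Delta_1=T_1$ is the unit, and
$\Delta_v*\Delta_w\cong\Delta_{vw}$ if $l(vw)=l(v)+l(w)$. For a simple
reflection $s$ there is a triangle $\Delta_s\to T_s\to\Delta_1$, and
$\Delta_s*T_s\cong T_s\cong T_s*\Delta_s$.

\item[(T3)] The rule $[\Delta_w]=w$ identifies the Grothendieck ring with
$\Z W$, and the $[T_w]$ form a basis. The object $T_\kappa:=T_{w_\kappa}$ is
filtered by the $\Delta_w$ with $w\in W_\kappa$, each occurring once. Hence
$[T_\kappa]=x_\kappa$, and $T_\kappa*T_\kappa$ is a sum of $|W_\kappa|$ copies
of $T_\kappa$.

\item[(T4)] Restriction to the stratum $w$, followed by reduction modulo the
monodromy, is a triangulated functor $i_w\colon\cH\to D^b(k)$. We have
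$i_w(\Delta_w)=i_w(T_w)=k$ and $i_w(\Delta_v)=0$ for $v\ne w$. Tilting objects
are sent to vector spaces in degree $0$.

\item[(T5)] The category $\cT_\kappa$ of tilting objects for $\bm L_\kappa$ is
the full monoidal subcategory of $\cT$ formed by the sums of the $T_w$ with
$w\in W_\kappa$.
\end{enumerate}
We write $\cT_L:=\cT_{(a,b)}$.

\begin{lemma}\label{la:sheaves}
\begin{enumerate}
\item[(a)] For $A\in\cT_{(b,a)}$ there is an isomorphism
$\Delta_\sigma*A\cong\mathrm{ad}(\sigma)_*(A)*\Delta_\sigma$ which is natural in
$A$ and compatible with convolution. In particular
$\Delta_\sigma*F(A)\cong F_L(A)*\Delta_\sigma$ for $A\in\cT_L$.
\item[(b)] If $T_w$ is a summand of $T_s*A$ with $A\in\cT$, then $sw<w$. If it
is a summand of $A*T_s$, then $ws<w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): Let $\bm V$ and $\bm V'$ be the unipotent radicals of the standard
parabolic subgroups with Levi complements $\bm L$ and $\bm L_{(b,a)}$. The open
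subset $\bm V\bm L\sigma\bm V'$ of $\bm G$ is isomorphic to
$\bm V\times\bm L\times\bm V'$. Extension by zero from it is therefore a functor
from the Hecke category of $\bm L$ to $\cH$. This functor commutes with left
convolution by $\cT_L$, and with right convolution by $\cT_{(b,a)}$ through
$\mathrm{ad}(\sigma)$. With the usual shift it sends the unit to $\Delta_\sigma$.

(b): The object $\Delta_s*T_w$ is a summand of $\Delta_s*T_s*A\cong T_s*A$, so
it is tilting. By (T1) the triangle $\Delta_s*T_w\to T_s*T_w\to T_w$ splits.
Suppose that $sw>w$. Restrict to the union of the strata $w$ and $sw$ and extend
by zero. This operation commutes with left convolution by $\Delta_s$ and $T_s$,
and it turns $T_w$ into $\Delta_w$. Cancelling $\Delta_w$, we find that
$\Delta_s\to T_s\to\Delta_1$ splits, which is absurd. The second assertion is
symmetric.
\end{proof}

\section{Characters}\label{sec:chars}

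\subsection{Partitions and symmetric groups}

We write $\lambda'$ for the conjugate of a partition $\lambda$ and $\unlhd$ for
the dominance order. Let $\lambda^{\le c}$ be the partition formed by the first
$c$ columns of $\lambda$, and $\lambda^{>c}$ the one formed by the remaining
columns. In the same way $\lambda_{\le t}$ and $\lambda_{>t}$ are formed by the
first $t$ rows and by the remaining rows. We put
$|\lambda|_c:=|\lambda^{\le c}|$. If $\lambda\unlhd\mu$ then
$|\lambda|_c\ge|\mu|_c$.

Let $\phi^\lambda$ be the irreducible representation of $S_n$ labelled by
$\lambda$, with $\phi^{(n)}$ trivial, and let
$\rho^\lambda:=\phi^\lambda\otimes\mathrm{sgn}=\phi^{\lambda'}$. By Young's
rule, $x_\kappa$ acts non-trivially on $\rho^\lambda$ if and only if $\lambda'$
dominates the partition obtained by sorting $\kappa$. The Littlewood--Richardson
coefficients are denoted by $c^\lambda_{\alpha\beta}$.

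\begin{lemma}\label{la:LR}
Let $\alpha\vdash a$ with $\alpha_1\le c$, let $\beta\vdash b$, and let
$\lambda\vdash a+b$ with $|\lambda|_c\le a$. Then $c^\lambda_{\alpha\beta}=1$ if
$(\alpha,\beta)=(\lambda^{\le c},\lambda^{>c})$, and
$c^\lambda_{\alpha\beta}=0$ otherwise.
\end{lemma}

\begin{proof}
If $c^\lambda_{\alpha\beta}\neq0$, then the diagram of $\alpha$ lies in that of
$\lambda^{\le c}$, so the two are equal. The skew diagram $\lambda/\alpha$ is
then a translate of the diagram of $\lambda^{>c}$.
\end{proof}

\subsection{Unipotent characters}

Let $R_w$ be the Deligne--Lusztig character of $G_n$ attached to $w\in W$ and
the trivial character. The unipotent characters are the
$\chi_\lambda=\pm\psi_\lambda$, $\lambda\vdash n$, where
\begin{equation}\label{eq:Rw}
R_w=\sum_\lambda\tr(ww_0,\phi^\lambda)\,\psi_\lambda .
\end{equation}
They are rational valued, and $\psi_{(n)}=1$. We write $\circ$ for Lusztig
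induction from $G_a\times G_b$ to $G_{a+b}$. It takes the Deligne--Lusztig
character of $(\bm L,F_L)$ attached to $w\in W_L$ to $R_{w\sigma}$, and
\begin{equation}\label{eq:prod}
\psi_\alpha\circ\psi_\beta=\sum_\lambda c^\lambda_{\alpha\beta}\,\psi_\lambda;
\end{equation}
see \cite{FS}. By Geck \cite{Ge}, the simple modules $S_\mu$ in the unipotent
blocks of $kG_n$ are labelled by the partitions of $n$ in such a way that the
multiplicities $d_{\lambda\mu}$ of $S_\mu$ in the reduction of $\chi_\lambda$
satisfy
\begin{equation}\label{eq:tri}
d_{\mu\mu}=1,\qquad d_{\lambda\mu}\ne0\ \Longrightarrow\ \lambda\unlhd\mu .
\end{equation}
For the empty partition we set $d_{\emptyset\emptyset}=1$. Let $P_\mu$ be the
projective cover of $S_\mu$. If $Q$ is a projective module, $Q_\uni$ denotes the
unipotent part of its ordinary character. Thus
$(P_\mu)_\uni=\sum_\lambda d_{\lambda\mu}\chi_\lambda$.

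\subsection{The Weil character}\label{subsec:weil}

By G\'erardin \cite[Theorem~3.3 and Section~4.9]{Ger}, for every $q$ there is an
$\cO[G_m\times G_N]$-lattice $\omega_{m,N}$ with character
\[
\zeta(h,g)=(-1)^{mN}(-q)^{\dim\ker(h\otimes g-1)} .
\]
For even $N$ its restriction to $G_m\times P$ is the Schr\"odinger model. This
has a basis indexed by $\Hom(X,E)$, which is permuted by $G_m\times\GL(X)$, and
$Z$ acts on the basis vector $x$ by the character of the form pulled back along
$x$. We make $G_m$ act on the right by inversion. For a character $\chi$ of
$G_m$ afforded by $M$, let $\Theta(\chi)$ be the character of
$\omega_{m,N}\otimes_{\cO G_m}M$.

For odd $q$ the next lemma is contained in \cite{AMR}. We give a proof which
covers even $q$ too.

\begin{lemma}\label{la:theta}
Let $\lambda\vdash m$ and $N=m+r$ with $r\ge\lambda_1$. Then $\Theta(\chi_\lambda)$
is the sum of $\chi_{(r,\lambda)}$ and of unipotent characters $\chi_\nu$ with
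$\nu_1>r$.
\end{lemma}

\begin{proof}
A conjugacy class of $G_n$ is given by partitions $\alpha_f$, one for each orbit
$f$ of $x\mapsto x^{-q}$ on $\overline{\F}_p^\times$. Put $t_f=(-q)^{-|f|}$. We
use the notation of \cite[Chapter~III]{Mac} for Hall--Littlewood functions, but
write $H_\alpha$ for $P_\alpha$. The characteristic map sends the indicator
function of the class to $\prod_f t_f^{n(\alpha_f)}H_{\alpha_f}(\bm x_f;t_f)$.
It is injective and turns $\circ$ into multiplication \cite{TV}. The centralizer
of the class has order
$(-1)^n\prod_f t_f^{-|\alpha_f|-2n(\alpha_f)}b_{\alpha_f}(t_f)$.

If $h$ and $g$ have types $(\alpha_f)$ and $(\beta_f)$, then
$(-q)^{\dim\ker(h^{-1}\otimes g-1)}=\prod_f t_f^{-(\alpha_f'|\beta_f')}$, where
$(\alpha'|\beta')=\sum_i\alpha'_i\beta'_i$. Warnaar's identity
\cite[Theorem~1.1]{Wa} reads
\[
\sum_{\alpha,\beta}t^{n(\alpha)+n(\beta)-(\alpha'|\beta')}
H_\alpha(\bm x;t)H_\beta(\bm y;t)
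=\prod_i\frac1{1-x_i}\,\prod_j\frac1{1-y_j}\,
\prod_{i,j}\frac{1-x_iy_j}{1-t^{-1}x_iy_j}.
\]
The first factor on the right is $\sum_\alpha t^{n(\alpha)}H_\alpha(\bm x;t)$,
and likewise for the second. By the Cauchy identity the third is
$\sum_\alpha t^{-|\alpha|}b_\alpha(t)H_\alpha(\bm x;t)H_\alpha(\bm y;t)$.
Take the product over all $f$. The first two factors then correspond to trivial
characters. By column orthogonality the third corresponds to the sum over $j$ of
$(-1)^j\sum_{\xi\in\Irr(G_j)}\bar\xi\boxtimes\xi$. Hence
\[
\zeta(h^{-1},g)=\pm\sum_{j=0}^m(-1)^j\sum_{\xi\in\Irr(G_j)}
(\bar\xi\circ1_{G_{m-j}})(h)\,(\xi\circ1_{G_{N-j}})(g).
\]
Lusztig induction respects Lusztig series, so only unipotent $\xi$ contribute to
$\Theta(\chi_\lambda)$. By \eqref{eq:prod} and Pieri's rule the terms with $j<m$
involve only $\chi_\nu$ with $\nu_1\ge N-j>r$. The term with $j=m$ is
$\pm\psi_\lambda\circ\psi_{(r)}$. It contains $\chi_{(r,\lambda)}$ with
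coefficient $\pm1$, and its other constituents have $\nu_1>r$. Since
$\Theta(\chi_\lambda)$ is a character, the coefficient is $1$.
\end{proof}

\section{Decomposition numbers}\label{sec:dec}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, $\ell$ a prime not dividing $q$, and let $\lambda,\mu$
be partitions of $n$. The $\ell$-modular decomposition numbers of the unitary
groups over $\F_q$ satisfy the following.
\begin{enumerate}
\item[(a)] If the first $c$ columns of $\lambda$ and of $\mu$ contain the same
number of boxes, then
\[
d_{\lambda\mu}=d_{\lambda^{\le c}\mu^{\le c}}\cdot d_{\lambda^{>c}\mu^{>c}}.
\]
\item[(b)] If the first $t$ rows of $\lambda$ and of $\mu$ contain the same
number of boxes, then
\[
d_{\lambda\mu}=d_{\lambda_{\le t}\mu_{\le t}}\cdot d_{\lambda_{>t}\mu_{>t}}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
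\item[(a)] The cases $c=1$ and $t=1$ are James's rules: a common first column or
a common first row may be deleted.
\item[(b)] Each known entry yields infinitely many others. For example, if
$\ell>3$ divides $q+1$, then $d_{(1^3),(2,1)}=2$ by \cite{OW}. So
$d_{(\nu,1^3),(\nu,2,1)}=2$ for every partition $\nu$ whose parts are all at
least $2$, and the value remains $2$ when equal columns are added on the left.
\item[(c)] If $\mu$ covers $\lambda$ in the dominance order, the theorem reduces
$d_{\lambda\mu}$ to one of the numbers $d_{(j-1,1),(j)}$ and
$d_{(1^j),(2,1^{j-2})}$.
\end{enumerate}
\end{remark}

In Section~\ref{subsec:DL} we describe the projective modules attached to
tilting sheaves, and in Section~\ref{subsec:ideals} we sort them by dominance.
Section~\ref{subsec:degree} shows that, modulo the PIMs beyond a vertical cut,
the complexes which realize Lusztig induction live in a single degree.
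Section~\ref{subsec:PIM} shows that they are indecomposable.
Section~\ref{subsec:long} uses the parabolic subgroup $P$ to remove a long first
row, and Section~\ref{subsec:proof} completes the proof.

\subsection{Projective modules from Deligne--Lusztig varieties}\label{subsec:DL}

In this section and in Lemma~\ref{la:ideals} we work with $(\bm L,F_L)$. We allow
$b=0$, so that everything applies to $(\bm G,F)$ as well. We write $\cP_L$ for
the category of finitely generated projective modules in the unipotent blocks of
$k\bm L^{F_L}$, and we drop the index $L$ when $b=0$.

\begin{theorem}[Eteve \cite{Et1,Et2}, Zhu \cite{Zh}]\label{thm:EZ}
The categorical trace of $F_L$ on the ind-completed Hecke category of $\bm L$ is
equivalent to the derived category of the sum of the unipotent blocks of
$k\bm L^{F_L}$. The canonical functor $\tau_L$ to the trace has the following
properties.
\begin{enumerate}
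\item[(a)] $\tau_L(\Delta_w)\cong R\Gamma_c(Y(w),k)e_w[l(w)]$, where $Y(w)$ is
the Deligne--Lusztig variety and $e_w$ is the principal block idempotent of
$k\bm T^{wF_L}$.
\item[(b)] $\tau_L(X)\in\cP_L$ for all $X\in\cT_L$.
\end{enumerate}
\end{theorem}

Zhu works with the subcategory on which the monodromy is locally nilpotent. This
has the same trace. Indeed, a $W_L$-invariant monodromy operator $z$ acts on the
trace in the same way as $F_L(z)$, and the differences $z-F_L(z)$ generate an
ideal of finite codimension.

By Theorem~\ref{thm:EZ}(a) and \eqref{eq:Rw}, we have for $X\in\cT_L$
\begin{equation}\label{eq:char}
\tau_L(X)_\uni=\pm\sum_{\alpha\vdash a,\ \beta\vdash b}
\tr\bigl([X]w_{(a,b)},\rho^\alpha\boxtimes\rho^\beta\bigr)\,
\psi_\alpha\boxtimes\psi_\beta,
\end{equation}
with a sign independent of $X$.

To describe the homomorphisms between these modules we use the horizontal trace;
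compare \cite[Section~6]{GHW}. Let $\mathcal A$ be an additive $k$-linear
monoidal category with duals and with a monoidal autoequivalence $F$. The
category $\Tr(\mathcal A,F)$ has the same objects as $\mathcal A$, and its
morphisms from $X$ to $Y$ form the coend
\[
\int^{A\in\mathcal A}\Hom(X*F(A),\,A*Y).
\]
Thus a morphism is a class $[A,f]$ with $f\colon X*F(A)\to A*Y$. We call $A$ its
\emph{label}. The relations are
\begin{equation}\label{eq:rel}
[A,\,f\circ(\id*F(h))]=[A',\,(h*\id)\circ f]
\end{equation}
for $h\colon A\to A'$ and $f\colon X*F(A')\to A*Y$. Composition is given by
$[B,g]\circ[A,f]=[A*B,(\id*g)\circ(f*\id)]$.

\begin{lemma}\label{la:ff}
The functor $\tau_L$ induces a fully faithful functor
$\Tr(\cT_L,F_L)\to\cP_L$.
\end{lemma}

\begin{proof}
By (T1) the ind-completed Hecke category is rigid and is generated by $\cT_L$.
For a rigid category the right adjoint of the multiplication is a functor of
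bimodule categories, and it sends the unit to the homotopy coend of
$A\boxtimes A^\vee$ over the generators \cite[Chapter~1, Section~9]{GR}. The
functor $\tau_L$ is obtained from the multiplication by base change. Hence
$R\Hom(\tau_LX,\tau_LY)$ is the homotopy coend of $R\Hom(X*F_L(A),A*Y)$ over
$A\in\cT_L$, with composition as above. By (T1) all the morphism complexes in
its bar construction are concentrated in degree $0$. So its cohomology in degree
$0$ is the ordinary coend.
\end{proof}

\begin{lemma}\label{la:formal}
\begin{enumerate}
\item[(a)] The identity of $X$ in $\Tr(\mathcal A,F)$ has a representative with
label $X*X^\vee$, where $X^\vee$ is a dual of $X$.
\item[(b)] If $f\colon X*F(A)\to A*Y$ factors through an object $B$ of
$\mathcal A$, then $[A,f]$ factors through $A^\vee*B$ in $\Tr(\mathcal A,F)$,
where $A^\vee$ is a dual of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
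(a): Apply \eqref{eq:rel} to the evaluation $h\colon X*X^\vee\to1$ and to
$f=\id*\mathrm{coev}\colon X\to X*X^\vee*X$. The right hand side is $[1,\id]$.

(b): The composite $X*F(A)\to B\to A*A^\vee*B$ defines a morphism
$X\to A^\vee*B$ with label $A$. The composite
$A^\vee*B\to A^\vee*A*Y\to Y$ defines a morphism with label $1$. By the zigzag
identity their product is $[A,f]$.
\end{proof}

\subsection{Ideals}\label{subsec:ideals}

Let $\Omega$ be a set of pairs $(\alpha,\beta)$ with $\alpha\vdash a$ and
$\beta\vdash b$ which is closed under going down in the product of the dominance
orders. Let $I_\Omega$ be the sum of the simple components of $\Q W_L$ belonging
to the $\rho^\alpha\boxtimes\rho^\beta$ with $(\alpha,\beta)\in\Omega$. Let
$\cT_\Omega$ consist of the $X\in\cT_L$ with $[X]\in I_\Omega$.

\begin{lemma}\label{la:ideals}
\begin{enumerate}
\item[(a)] $\cT_\Omega$ is closed under direct summands and under convolution
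with $\cT_L$ on both sides. It is the smallest additive subcategory with these
properties which contains the $T_{(\alpha',\beta')}$ for
$(\alpha,\beta)\in\Omega$. The classes of its indecomposable objects form a basis
of $I_\Omega$.
\item[(b)] The PIMs which are summands of some $\tau_L(X)$ with
$X\in\cT_\Omega$ are exactly the $P_\alpha\boxtimes P_\beta$ with
$(\alpha,\beta)\in\Omega$. The classes of these $\tau_L(X)$ span the same
rational vector space as the classes of these PIMs.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes $[A]$ with $A\in\cT_L$ span $\Q W_L$. So by \eqref{eq:char}, an
object $X$ lies in $\cT_\Omega$ if and only if, for all $A\in\cT_L$, every
unipotent constituent of $\tau_L(X*A)$ has its label in $\Omega$. Since
$\tau_L(X*A)$ is a projective module and not merely a virtual one, this condition
passes to direct summands of $X$. Closure under convolution is clear.

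By Young's rule the elements $x_{(\alpha',\beta')}$ with $(\alpha,\beta)\in\Omega$
generate the ideal $I_\Omega$. Hence the subcategory generated by the
$T_{(\alpha',\beta')}$ lies in $\cT_\Omega$, and the classes of its
indecomposable objects span $I_\Omega$. The $[T_w]$ are linearly independent, so
it equals $\cT_\Omega$. This proves (a).

By \eqref{eq:char} the characters $\tau_L(X)_\uni$ with $X\in\cT_\Omega$ span the
same space as the $\chi_\alpha\boxtimes\chi_\beta$ with $(\alpha,\beta)\in\Omega$.
By \eqref{eq:tri} every PIM occurring in such a $\tau_L(X)$ has its label in
$\Omega$, and the unipotent parts of the PIMs with label in $\Omega$ form a basis
of this space. This gives (b).
\end{proof}

\begin{hypothesis}\label{hyp}
Until the end of Section~\ref{subsec:PIM} we fix positive integers $a$, $b$, $c$
with $a+b=n$.
\end{hypothesis}

We apply Lemma~\ref{la:ideals} twice.
\begin{itemize}
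\item For $\bm G$ and the set of all $\lambda$ with $|\lambda|_c>a$, we obtain an
ideal $J$ of $\Q W$ and a subcategory $\cJ$ of $\cT$. Both are $F$-stable. By
Young's rule $T_\kappa\in\cJ$ whenever some $c$ or fewer parts of $\kappa$ have
sum greater than $a$.
\item For $\bm L$ and the set of all $(\alpha,\beta)$ with $\alpha_1\le c$, we
obtain an ideal $\epsilon\,\Q W_L$, with $\epsilon$ a central idempotent, and a
subcategory $\cI$ of $\cT_L$. It is generated by the $T_{(\nu,1^b)}$, where
$\nu\vdash a$ has at most $c$ parts.
\end{itemize}
Let $\bT$ be the quotient of $\cT$ by the morphisms which factor through $\cJ$.
It is a Krull--Schmidt monoidal category with duals, on which $F$ acts.

The following lemma is a form of Smith's theorem \cite{Sm} on restriction to
Levi subgroups.

\begin{lemma}\label{la:smith}
Let $X,Y\in\cI$ and $A\in\cT$. Then $X*A*Y$ is the direct sum of an object of
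$\cT_L$ and an object of $\cJ$.
\end{lemma}

\begin{proof}
The algebra $\Q W/J$ is the product of the $\End(\rho^\lambda)$ with
$|\lambda|_c\le a$. By Lemma~\ref{la:LR}, the $W_L$-module
$\epsilon\rho^\lambda$ is zero if $|\lambda|_c<a$, and it is
$\rho^{\lambda^{\le c}}\boxtimes\rho^{\lambda^{>c}}$ if $|\lambda|_c=a$. These
modules are absolutely simple and pairwise non-isomorphic. So $\epsilon\,\Q W_L$
maps onto $\epsilon(\Q W/J)\epsilon$, and therefore $[X*A*Y]\in\Q W_L+J$. The
space $\Q W_L+J$ is spanned by the classes of those $T_w$ which lie in $\cT_L$ or
in $\cJ$. The claim follows from the linear independence of the $[T_w]$.
\end{proof}

\subsection{Concentration in one degree}\label{subsec:degree}

We begin with the case in which one strand crosses one block. The resulting
complex is the simplest of the Rickard complexes of \cite{CR}.

\begin{lemma}\label{la:two}
Let $m\ge1$. In the Hecke category of $\GL_{m+1}$, the object
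$C:=T_{(m,1)}*\Delta_{\sigma_{m,1}}$ is isomorphic to a complex
$T_{(m+1)}\to B$ of tilting objects, placed in degrees $0$ and $1$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{m,1}$ and let $C^\bullet$ be the minimal complex of tilting
objects which represents $C$. By Lemma~\ref{la:sheaves}(a) and (T3), the object
$T_{(m,1)}*\Delta_\sigma*T_{(1,m)}$ is a sum of $m!$ copies of $C$. By (T2),
$\Delta_\sigma$ is represented by a complex in non-negative degrees. So
$C^\bullet$ lies in non-negative degrees. By Lemma~\ref{la:sheaves}(b), only
those $T_w$ occur in it for which $w$ is the longest element of
$W_{(m,1)}wW_{(1,m)}$. There are two such double cosets. One is
$W_{(m,1)}\sigma$, with longest element $w_0$. Let $v$ be the longest element of
the other.

The object $C$ is filtered by the $\Delta_w$ with $w\in W_{(m,1)}\sigma$, each
occurring once. Hence $i_{w_0}(C)=k$ and $i_v(C)=0$. As $i_w(T_w)=k$, the functor
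$i_w$ kills the radical of $\End(T_w)$. So the differential of
$i_{w_0}(C^\bullet)$ vanishes, and $T_{w_0}=T_{(m+1)}$ occurs exactly once in
$C^\bullet$, in degree $0$.

Now consider the acyclic complex $i_v(C^\bullet)$. By (T3) and (T4), each
indecomposable summand of a term of $C^\bullet$ contributes one dimension to it.
The components of the differential between copies of $T_v$ vanish, and there is
nothing in degree $-1$. Thus the only non-zero components start at $T_{w_0}$, and
the differential has rank at most $1$. It follows that $T_v$ occurs exactly once,
in degree $1$.
\end{proof}

\begin{lemma}\label{la:degree}
Let $X\in\cI$. Then $X*\Delta_\sigma[bc]$ is isomorphic in $K^b(\bT)$ to an
object $X^\sharp$ of $\bT$.
\end{lemma}

\begin{proof}
The assertion passes to direct sums and direct summands. By
Lemma~\ref{la:sheaves}(a) it also passes to convolutions with objects of $\cT_L$
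on either side. So we may assume that $X=T_{(\nu,1^b)}$, where $\nu\vdash a$ has
at most $c$ parts. If $\nu$ has fewer than $c$ parts, then $X\in\cJ$ and there is
nothing to prove. Let $\nu$ have exactly $c$ parts.

We move the $b$ parts $1$ to the left across the parts of $\nu$, one at a time.
This gives compositions
$\kappa_0=(\nu,1^b),\kappa_1,\dots,\kappa_{bc}=(1^b,\nu)$ and a factorization
$\sigma=y_1\cdots y_{bc}$ in which the lengths add. Here $y_i$ is a translate of
some $\sigma_{m,1}$, and it exchanges a part $m$ of $\nu$ with the adjacent part
$1$ in $\kappa_{i-1}$. By Lemma~\ref{la:sheaves}(a) we have
$T_{\kappa_{i-1}}*\Delta_{y_i}\cong\Delta_{y_i}*T_{\kappa_i}$. Therefore
\[
(T_{\kappa_0}*\Delta_{y_1})*(T_{\kappa_1}*\Delta_{y_2})*\cdots*
(T_{\kappa_{bc-1}}*\Delta_{y_{bc}})
\]
is a direct sum of copies of $X*\Delta_\sigma$.

By Lemma~\ref{la:two}, the $i$-th factor is a complex $T_\kappa\to B$ in degrees
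$0$ and $1$, where $\kappa$ arises from $\kappa_{i-1}$ by merging the two parts
$m$ and $1$. This $\kappa$ has $c$ parts with sum $a+1$, so $T_\kappa\in\cJ$. In
$K^b(\bT)$ each factor is thus concentrated in degree $1$, and the product is
concentrated in degree $bc$.
\end{proof}

\subsection{Lusztig induction of PIMs}\label{subsec:PIM}

Let $\cP_\cI\subseteq\cP_L$ consist of the sums of the $P_\alpha\boxtimes P_\beta$
with $\alpha_1\le c$. Let $\bP$ be the quotient of $\cP$ by the morphisms which
factor through sums of $P_\lambda$ with $|\lambda|_c>a$. The indecomposable
objects of $\bP$ are the $P_\lambda$ with $|\lambda|_c\le a$. For a virtual
character of $G_n$, let $\pi$ denote the projection onto the span of the
$\chi_\lambda$ with $|\lambda|_c\le a$. By \eqref{eq:tri}, $\pi(Q_\uni)$ is well
defined for $Q\in\bP$.

\begin{lemma}\label{la:full}
There is a full additive functor $\Phi\colon\cP_\cI\to\bP$ such that, for all
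$Q\in\cP_\cI$, the character $\pi(\Phi(Q)_\uni)$ is, up to sign, the image under
$\pi$ of the Lusztig induction of $Q_\uni$.
\end{lemma}

\begin{proof}
The morphism spaces of $\Tr(\bT,F)$ are the quotients of those of $\Tr(\cT,F)$ by
the classes $[A,f]$ in which $f$ factors through $\cJ$. By Lemmas~\ref{la:ff},
\ref{la:formal}(b) and~\ref{la:ideals}, the functor $\tau$ therefore induces a
full functor $\Tr(\bT,F)\to\bP$.

Let $\Tr(\cI)$ be the full subcategory of $\Tr(\cT_L,F_L)$ on the objects of
$\cI$. For each $X\in\cI$ fix $X^\sharp$ and an isomorphism as in
Lemma~\ref{la:degree}. Let $X,Y\in\cI$ and $A\in\cT_L$. In $K^b(\bT)$,
Lemma~\ref{la:sheaves}(a) gives
\[
X^\sharp*F(A)\cong X*F_L(A)*\Delta_\sigma[bc],\qquad
A*Y^\sharp\cong A*Y*\Delta_\sigma[bc].
\]
Since $\Delta_\sigma$ is invertible, we obtain a surjection $f\mapsto f^\sharp$,
\begin{equation}\label{eq:sharp}
\begin{split}
\Hom_{\cT_L}(X*F_L(A),A*Y)&\twoheadrightarrow\Hom_{\bT}(X*F_L(A),A*Y)\\
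&\cong\Hom_{\bT}(X^\sharp*F(A),A*Y^\sharp).
\end{split}
\end{equation}
The isomorphism of Lemma~\ref{la:sheaves}(a) is natural and compatible with
convolution. So $[A,f]\mapsto[A,f^\sharp]$ respects the relations \eqref{eq:rel}
and composition, and we get a functor $\Tr(\cI)\to\Tr(\bT,F)$.

We claim that this functor is full. Let $g\colon X^\sharp\to Y^\sharp$ be a
morphism with an arbitrary label $A\in\cT$. By Lemma~\ref{la:formal}(a), applied
in $\Tr(\cI)$, the identities of $X^\sharp$ and $Y^\sharp$ have representatives
with labels $A_1,A_2\in\cI$. Hence $g=\id\circ g\circ\id$ has a representative
with label $A_1*A*A_2$. By Lemma~\ref{la:smith} this label is isomorphic in $\bT$
to an object of $\cT_L$. The surjectivity of \eqref{eq:sharp} now proves the
claim.

We have constructed a full functor $\Tr(\cI)\to\bP$. As $\bP$ is idempotent
complete, it extends to a full functor on the idempotent completion of
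$\Tr(\cI)$. By Lemmas~\ref{la:ff} and~\ref{la:ideals}(b) this completion is
$\cP_\cI$. We take the extension as $\Phi$.

By Lemma~\ref{la:ideals}(b) it suffices to check the statement on characters for
$Q=\tau_L(X)$ with $X\in\cI$. Write $[X]=\sum_{w\in W_L}m_ww$. Then
$[X^\sharp]\equiv(-1)^{bc}\sum_w m_w\,w\sigma$ modulo $J$. Hence
\[
\pi(\Phi(Q)_\uni)=(-1)^{bc+ab}\,\pi\Bigl(\sum_w(-1)^{l(w)}m_wR_{w\sigma}\Bigr),
\]
and the sum in brackets is the Lusztig induction of $Q_\uni$.
\end{proof}

\subsection{Long first rows}\label{subsec:long}

We now turn to the parabolic subgroup of Section~\ref{subsec:par}. In
characteristic $0$ the combination of $D$ with the Weil representation is the eta
correspondence of Gurevich and Howe \cite{GH}; see also \cite{GLT}.

\begin{lemma}\label{la:long}
Let $r\ge m$ and suppose that $N=m+r$ is even. Then
$d_{(r,\lambda),(r,\mu)}=d_{\lambda\mu}$ for all partitions $\lambda,\mu$ of $m$.
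\end{lemma}

\begin{proof}
We use the Schr\"odinger model from Section~\ref{subsec:weil}. The maps $X\to E$
along which the form of $E$ pulls back to $\delta$ are the $hx_0$ with $h\in G_m$.
Thus $D(\omega_{m,N})$ is the regular $\cO G_m$-bimodule, and
\begin{equation}\label{eq:inv}
D(\omega_{m,N}\otimes_{\cO G_m}M)\cong M
\end{equation}
for every $\cO G_m$-module $M$.

Let $\nu\vdash N$ with $\nu_1>r$. By Lemma~\ref{la:theta}, $\chi_\nu$ occurs in
$\omega_{m',N}$ for $m'=N-\nu_1<m$. Only forms of rank at most $m'$ occur in the
restriction of this module to $Z$. Hence $D(\chi_\nu)=0$, and so $D(S_\nu)=0$.
Lemma~\ref{la:theta} and \eqref{eq:inv} now give
$D(\chi_{(r,\lambda)})=\chi_\lambda$ for all $\lambda\vdash m$.

Choose a lattice $M$ affording $\chi_\mu$ which maps onto $S_\mu$, and put
$\widetilde M=\omega_{m,N}\otimes_{\cO G_m}M$. By \eqref{eq:inv}, the quotient
$\omega_{m,N}\otimes_{\cO G_m}S_\mu$ of $\widetilde M$ has a composition factor
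$S$ with $D(S)\cong S_\mu$. Since $D(\widetilde M)\cong M$ is torsion-free, $D$
kills the torsion submodule of $\widetilde M$. So $S$ occurs in the reduction of
$\Theta(\chi_\mu)$, and therefore in the reduction of $\chi_{(r,\mu)}$.

By \eqref{eq:tri} we have $S=S_\nu$ with $\nu\unrhd(r,\mu)$. As $D(S)\neq0$, it
follows that $\nu=(r,\kappa)$ with $\kappa\unrhd\mu$. On the other hand,
$S_\mu\cong D(S_{(r,\kappa)})$ occurs in the reduction of
$D(\chi_{(r,\kappa)})=\chi_\kappa$, so that $\kappa\unlhd\mu$. We have shown that
$D(S_{(r,\mu)})\cong S_\mu$ for all $\mu\vdash m$.

Every composition factor of the reduction of $\chi_{(r,\lambda)}$ is either some
$S_{(r,\mu)}$ or some $S_\nu$ with $\nu_1>r$. Applying $D$ to this reduction gives
the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof}

We treat the vertical cuts first and deduce the horizontal ones from them.

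\begin{lemma}\label{la:vertical}
Part (a) of Theorem~\ref{thm:main} holds.
\end{lemma}

\begin{proof}
Let $a=|\mu|_c$ and $b=n-a$. We may assume that $a,b\geq 1$, so that
Hypothesis~\ref{hyp} is satisfied. Let
$Q=P_{\mu^{\le c}}\boxtimes P_{\mu^{>c}}\in\cP_\cI$. By Lemma~\ref{la:full},
$\End(\Phi(Q))$ is a quotient of the local ring $\End(Q)$. Hence $\Phi(Q)$ is zero
or indecomposable.

All unipotent constituents $\chi_\alpha\boxtimes\chi_\beta$ of $Q$ have
$\alpha_1\le c$. So Lemma~\ref{la:full}, equation \eqref{eq:prod} and
Lemma~\ref{la:LR} give
\[
\pi(\Phi(Q)_\uni)=\sum_{|\lambda|_c=a}
\pm\,d_{\lambda^{\le c}\mu^{\le c}}\,d_{\lambda^{>c}\mu^{>c}}\,\chi_\lambda .
\]
The coefficient of $\chi_\mu$ is $\pm1$. Thus $\Phi(Q)\cong P_\kappa$ for some
$\kappa$ with $|\kappa|_c\le a$, and all signs are positive. As
$d_{\kappa\kappa}=1$, the character $\chi_\kappa$ occurs in the sum. This forces
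$|\kappa|_c=a$, $\kappa^{\le c}\unlhd\mu^{\le c}$ and
$\kappa^{>c}\unlhd\mu^{>c}$, whence $\kappa\unlhd\mu$. As $d_{\mu\kappa}=1$, we
also have $\mu\unlhd\kappa$. So $\kappa=\mu$, and comparing coefficients finishes
the proof.
\end{proof}

\begin{corollary}\label{cor:row}
Let $\lambda,\mu\vdash m$ and $c\ge\max(\lambda_1,\mu_1,1)$. Then
$d_{(c,\lambda),(c,\mu)}=d_{\lambda\mu}$.
\end{corollary}

\begin{proof}
Choose $r\ge\max(c,m)$ such that $m+r$ is even. Cut $(r,\lambda)$ and $(r,\mu)$
after column $c$. The left parts are $(c,\lambda)$ and $(c,\mu)$, and both right
parts are $(r-c)$. Lemmas~\ref{la:vertical} and~\ref{la:long} give
$d_{(c,\lambda),(c,\mu)}=d_{(r,\lambda),(r,\mu)}=d_{\lambda\mu}$.
\end{proof}

\begin{corollary}
Part (b) of Theorem~\ref{thm:main} holds.
\end{corollary}

\begin{proof}
Under the assumption of (b), we have $\lambda\unlhd\mu$ if and only if
$\lambda_{\le t}\unlhd\mu_{\le t}$ and $\lambda_{>t}\unlhd\mu_{>t}$. If this
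fails, both sides of the formula vanish by \eqref{eq:tri}. Otherwise
$\lambda_t\ge\mu_t\ge\mu_{t+1}\ge\lambda_{t+1}$. Put $c=\mu_t$. If $c=0$, then
$\lambda_{>t}$ and $\mu_{>t}$ are empty and there is nothing to show.

Let $c\geq1$. Then $\lambda^{\le c}=(c^t,\lambda_{>t})$ and
$\mu^{\le c}=(c^t,\mu_{>t})$, and these have the same size. By
Lemma~\ref{la:vertical} and $t$ applications of Corollary~\ref{cor:row},
\[
d_{\lambda\mu}=d_{\lambda_{>t}\mu_{>t}}\cdot d_{\lambda^{>c}\mu^{>c}}.
\]
Finally cut $\lambda_{\le t}$ and $\mu_{\le t}$ after column $c$. Both left parts
are $(c^t)$, and the right parts are $\lambda^{>c}$ and $\mu^{>c}$. So
Lemma~\ref{la:vertical} gives
$d_{\lambda_{\le t}\mu_{\le t}}=d_{\lambda^{>c}\mu^{>c}}$.
\end{proof}

\end{document}
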